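# An infinite group all of whose ergodic actions are mixing of all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite finitely generated group for which every ergodic probability-measure-preserving action is mixing of all orders. In particular, there is an infinite discrete group with the Howe–Moore property. For this group, mixing along any infinite set, however sparse, forces mixing of all orders.

## 1. Introduction

Actions are measure-preserving actions of countable groups on standard probability spaces $(\Omega,\mathbb P)$. We write $gf=f\circ g^{-1}$, and $g\to\infty$ means that $g$ leaves every finite set.

An action is *mixing along* an infinite set $M\subset G$ if $\mathbb P(gA\cap B)\to\mathbb P(A)\mathbb P(B)$ as $g\to\infty$ in $M$. It is *mixing of all orders* if, for all $r$ and all bounded $f_1,\dots,f_r$,
$$\int\prod_{i=1}^r g_if_i\longrightarrow\prod_{i=1}^r\int f_i\qquad\text{as } g_i^{-1}g_l\to\infty\text{ for all }i\ne l .$$

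Bergelson asked whether mixing along a thin set of times can force mild mixing. Ryzhikov [Ry] showed that it cannot in $\mathbb Z$ or $\mathbb Z^n$: every set of density zero is a mixing set for some rigid action. He left general groups as a problem.

For general groups a more basic question comes first. *Does every countably infinite group have even one ergodic action that is not mixing?* This is the discrete Howe–Moore problem. A group has the *Howe–Moore property* if every matrix coefficient of every unitary representation without nonzero invariant vectors vanishes at infinity.

**Previous results.**

- Howe and Moore [HM] proved the property for simple algebraic groups over local fields. Burger and Mozes [BM] proved it for certain groups of tree automorphisms. Mozes [Mo] obtained mixing of all orders for simple Lie groups with finite centre. None of these groups is discrete.
- Groups for which ergodicity implies mixing were studied by Schmidt [Sc]; see also [BR, CCLTV]. To my knowledge, the existence of an infinite discrete example has remained open.
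- The closest discrete results I know are Olshanskii's infinite groups with all proper subgroups finite (see [Ols]), which is a necessary condition, and the uniformly Kazhdan groups of Osin and Sonkin [OS].

This account and the references are from memory.

**Theorem 1.** *Every non-elementary torsion-free hyperbolic group, for example the free group of rank two, has an infinite quotient $G$ with the following properties.*

1. *Every ergodic action of $G$ is mixing of all orders.*
2. *$G$ has the Howe–Moore property.*
3. *$G$ is simple, has property (T), and all its proper subgroups are finite.*

Mixing along an infinite set implies ergodicity. So for this group Bergelson's question has the strongest possible positive answer.

**Corollary.** *For every infinite $M\subset G$, every action of $G$ that is mixing along $M$ is mixing of all orders. Every positive definite function on $G$ has a limit at infinity.*

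**Method.** The group $G$ is a limit of Dehn fillings of hyperbolic groups. Proposition 2 shows that an average with small norm in the regular representation can be forced to be small in all ergodic actions. It develops the idea of Gromov and Silberman [Gr] of imposing randomly labelled expanders as relations.

That alone is not enough. Mixing concerns all sequences tending to infinity, and each new relation may spoil averages that have not yet been treated. Proposition 3 bounds this damage uniformly over the whole quotient, so that it can be repaired at the next step. Its proof uses Powers' averaging argument [Po] and the familiar tensor-power trick.

Standard facts of hyperbolic geometry are taken from [BH, CDP]. The Dehn filling and graphical small cancellation theorems are stated where they are used.

## 2. The two main propositions

We often use the same letter for an object and its image in a quotient group.

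For a finitely supported probability measure $\mu$ on $H$ and a unitary representation $\pi$, put $\pi(\mu)=\sum\mu(h)\pi(h)$. Let $\rho_H(\mu)=\|\lambda_H(\mu)\|$, where $\lambda_H$ is the regular representation. Then
$$(\mu_1*\dots*\mu_n)(h)\le\prod_i\rho_H(\mu_i)\qquad(h\in H).\tag{1}$$
By Kesten's return probability formula, $\rho$ can only increase on passing to a quotient.

**Patterns.** An *$r$-pattern* on $H$, for $r\ge2$, is a finitely supported probability measure $\mathbf m$ on $H^r$. Its *radius* is
$$\rho_H(\mathbf m)=\max_{i\ne l}\rho_H(\text{law of }g_i^{-1}g_l).$$
Given an action, put
$$I(\mathbf m;f_1,\dots,f_r)=\sum\mathbf m(g_1,\dots,g_r)\int\prod_i g_if_i .$$
The pattern is *$\varepsilon$-mixing in $H$* if $|I(\mathbf m;f_1,\dots,f_r)|\le\varepsilon$ for every ergodic action of $H$ and all $f_i:\Omega\to[-1,1]$ of which at least one has mean zero. This property passes to quotients.

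Let $u_F$ be the uniform measure on a finite nonempty set $F$. Define the 2-pattern
$$\mathbf m_{F,g}=\delta_1\times(u_F*\delta_g*u_F),$$
and put
$$\operatorname{Bad}_H(F)=\{g\in H:\rho_H(\mathbf m_{F,g})>2|F|^{-1/2}\}.$$
Call $F$ *periodic* if all elements of $F^{-1}F$ have finite order. The same then holds for $FF^{-1}$.

**Groups and fillings.** A group is *admissible* if it is infinite and hyperbolic, has property (T), has no element of order two, and each nontrivial element of finite order has finite centralizer.

An infinite virtually cyclic subgroup of an admissible group has no nontrivial finite normal subgroup and is not dihedral, so it is cyclic. Hence each element $w$ of infinite order lies in a maximal cyclic subgroup $E(w)$, which is quasiconvex and malnormal.

Let $H$ be admissible. Let $\mathcal P$ be a finite, possibly empty, family of nontrivial free quasiconvex subgroups. Assume it is *malnormal*: if $P,Q\in\mathcal P$ and $P\cap hQh^{-1}\ne1$, then $P$ and $Q$ are the same member and $h\in P$. A *filling sequence* is a sequence of quotients
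$$q_k:H\to H_k=H/\langle\!\langle K_{P,k}:P\in\mathcal P\rangle\!\rangle,\qquad K_{P,k}\lhd P,$$
such that:

- each $P/K_{P,k}$ is torsion-free hyperbolic or cyclic of odd order;
- each nontrivial element of $P$ lies in $K_{P,k}$ for only finitely many $k$.

**Proposition 2 (forcing).** *For $r\ge2$ and $0<\varepsilon\le1$ there is $\kappa(r,\varepsilon)>0$ with the following property. Let $H$ be admissible and $w\in H$. Let $\mathbf m_j$, $1\le j\le J$, be $r_j$-patterns with $\rho_H(\mathbf m_j)\le\kappa(r_j,\varepsilon_j)$. Then there is a filling sequence such that, for all large $k$, the group $H_k$ is infinite, $w$ has finite order in $H_k$, and each $\mathbf m_j$ is $\varepsilon_j$-mixing in $H_k$.*

It is essential that $\kappa$ does not depend on $H$.

**Proposition 3 (stability).** *Let $H$ be admissible, $F\subset H$ periodic, and $(H_k)$ a filling sequence.*

*(a) The set $\operatorname{Bad}_H(F)$ is finite.*

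*(b) For all large $k$, if $H_k$ is infinite then it is admissible.*

*(c) For all large $k$,*
$$\rho_{H_k}(\mathbf m_{F,g})\le2|F|^{-1/6}\qquad\text{for every }g\in H_k\setminus q_k(\operatorname{Bad}_H(F)).$$

## 3. Proof of Theorem 1 from the propositions

### The construction

Two non-elementary torsion-free hyperbolic groups have a common quotient of the same kind [Ols]. Apply this to the given group and a torsion-free cocompact lattice in $Sp(2,1)$, which has property (T). We obtain an admissible quotient $G_1$.

Enumerate the elements $w_1,w_2,\dots$ of $G_1$, its nonempty finite subsets $F_1,F_2,\dots$, and its patterns with rational weights $\mathbf m_1,\mathbf m_2,\dots$.

Suppose the admissible quotient $G_n$ has been constructed. Let $\mathcal F_n$ consist of those $F_i$, $i\le n$, that map injectively onto periodic subsets of $G_n$. Let $\mathcal L_n$ consist of the following patterns on $G_n$:
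$$\mathbf m_1,\dots,\mathbf m_n,\qquad\text{and}\qquad\mathbf m_{F,g}\quad\big(F\in\mathcal F_n,\ g\in\operatorname{Bad}_{G_n}(F)\big).$$
This list is finite by Proposition 3(a).

Apply Proposition 2, and go far enough along the resulting filling sequence for Proposition 3 to apply to every $F\in\mathcal F_n$. This gives an admissible quotient $G_{n+1}$ of $G_n$ such that:

- **(C1)** $w_n$ has finite order in $G_{n+1}$.
- **(C2)** If $\mathbf m\in\mathcal L_n$ is an $r$-pattern, $j\le n$, and $\rho_{G_n}(\mathbf m)\le\kappa(r,1/j)$, then $\mathbf m$ is $1/j$-mixing in $G_{n+1}$.
- **(C3)** If $F\in\mathcal F_n$ and $g\in G_{n+1}$ is outside the image of $\operatorname{Bad}_{G_n}(F)$, then $\rho_{G_{n+1}}(\mathbf m_{F,g})\le2|F|^{-1/6}$.

Let $G$ be the direct limit. It is a torsion group with property (T). It is infinite, because a finite limit would be finitely presented and hence equal to some $G_n$. In particular $G$ is nonamenable.

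The following is immediate from (C2).

**Claim 1.** *A rational $r$-pattern on $G_1$ whose radius in $G_n$ is at most $\kappa(r,1/j)$ for all large $n$ is $1/j$-mixing in $G$.*

**Claim 2.** *If $F\subset G$ is finite and $2|F|^{-1/6}\le\kappa(2,1/j)$, then $\mathbf m_{F,g}$ is $1/j$-mixing in $G$ for all but finitely many $g\in G$.*

*Proof.* Lift $F$ bijectively to $G_1$. Choose $n_0\ge j$ such that $F\in\mathcal F_n$ for all $n\ge n_0$. For these $n$, let $B_n\subset G$ be the image of $\operatorname{Bad}_{G_n}(F)$. We prove the assertion for every $g$ outside the finite set $B_{n_0}$.

If $g$ lies in no $B_n$, lift it to $G_1$ and apply Claim 1.

Otherwise let $n>n_0$ be least with $g\in B_n$, and choose a preimage $g'\in\operatorname{Bad}_{G_n}(F)$. By minimality, $g'$ is outside the image of $\operatorname{Bad}_{G_{n-1}}(F)$. Thus (C3) gives $\rho_{G_n}(\mathbf m_{F,g'})\le\kappa(2,1/j)$. Since $\mathbf m_{F,g'}\in\mathcal L_n$, (C2) applies. ∎

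### Ergodic actions are mixing

Let $\pi$ be the Koopman representation of an ergodic action on the real space $L^2_0$ of mean-zero functions. Suppose that $\pi(a_k)\to T$ weakly, with the $a_k$ distinct. By weak compactness it suffices to show that $T=0$.

Take $f,f'\in L^2_0$ bounded by 1. Fix $j$, and take $N$ with $2N^{-1/6}\le\kappa(2,1/j)$. For $k_1<\dots<k_N$, apply Claim 2 with $F=\{a_{k_1},\dots,a_{k_N}\}$ and $g=a_k^{-1}$. Letting $k\to\infty$ gives
$$\Big|\frac1{N^2}\sum_{i,l}\langle\pi(a_{k_i})T^*\pi(a_{k_l})f,f'\rangle\Big|\le\frac1j .$$
The terms with $i=l$ contribute at most $1/N$. Let $k_N,k_{N-1},\dots,k_1$ tend to infinity successively. Each other term tends to $\langle TT^*Tf,f'\rangle$, so
$$(1-1/N)\,|\langle TT^*Tf,f'\rangle|\le1/j+1/N .$$
Letting $N\to\infty$ and then $j\to\infty$ gives $TT^*T=0$. Hence $(T^*T)^2=0$ and $T=0$.

### The Howe–Moore property

A nontrivial finite-dimensional unitary representation of $G$ would give an ergodic, non-mixing action by translations on the closure of its image. So there is none.

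Consequently, a unitary representation $\pi$ without invariant vectors has no nonzero finite-dimensional subrepresentation. We may assume $\pi$ is separable. The Gaussian action of its realification is then ergodic, and its Koopman representation on $L_0^2$ contains that realification [KL]. This action is mixing, so the coefficients of $\pi$ vanish at infinity. This proves part 2.

### Mixing of all orders

Every bounded functional on $C^*_r(G)$ is a coefficient of a representation of $C_r^*(G)$. Such a representation has no invariant vector, since $G$ is nonamenable. By part 2,
$$\lambda_G(g)\to0\quad\text{weakly in the Banach space }C^*_r(G)\text{ as }g\to\infty.\tag{2}$$

Suppose an ergodic action is not mixing of all orders. By multilinearity, after passing to a subsequence and changing a sign, we find an integer $j$, functions $f_i:\Omega\to[-1,1]$ of which one has mean zero, and tuples $(g_{1,k},\dots,g_{r,k})$ such that
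$$g_{i,k}^{-1}g_{l,k}\to\infty\quad(i\neq l),\qquad\int\prod_i g_{i,k}f_i\ge2/j\quad\text{for all }k.$$
Apply (2) and Mazur's theorem in $\bigoplus_{i\ne l}C^*_r(G)$. We obtain a rational pattern $\mathbf m$ supported on these tuples with $\rho_G(\mathbf m)<\kappa(r,1/j)$. A rational lift to $G_1$ satisfies the same bound in every $G_n$. By Claim 1, $|I(\mathbf m;f_1,\dots,f_r)|\le1/j$, a contradiction. This proves part 1.

### Subgroups

A proper subgroup $L$ has infinite index, since $G$ has no nontrivial finite-dimensional representation. Then $\ell^2(G/L)$ has no invariant vector, and $1_L$ is one of its coefficients. So $L$ is finite.

A finite normal subgroup has a centralizer of finite index and is therefore central. A central element of $G$ lifts to a central torsion element of some $G_n$, which is trivial by admissibility. This proves part 3. ∎

## 4. Proof of Proposition 3

### 4.1 The filling theorem

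A hyperbolic group is hyperbolic relative to any finite malnormal family of quasiconvex subgroups [Bo, Theorem 7.11].

Let $X$ be the cusped graph of $(H,\mathcal P)$ [GM1]. It is the Cayley graph with a combinatorial horoball attached along each coset $hP$. It is locally finite and hyperbolic, and $H$ acts properly on it. Each horoball has a single limit point in $\partial X$; both the horoball and this point have stabilizer $hPh^{-1}$. The *depth* of a vertex is its distance to $H$. If $\mathcal P$ is empty, $X$ is the Cayley graph.

We use the Dehn filling theorem [Os, Theorem 1.1 and Corollary 1.2] together with uniform hyperbolicity of the filled spaces ([AGM, Proposition 2.3]; see also [GM2, §2]). They give a constant $\delta$ for which the following hold.

- **(D1)** For large $k$, the groups $P/K_{P,k}$ embed in $H_k$, and $H_k$ is hyperbolic relative to them. In particular $H_k$ is hyperbolic.
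- **(D2)** For large $k$, both $X$ and $X_k=\ker q_k\backslash X$ are $\delta$-hyperbolic. Up to loops and multiple edges, $X_k$ is the cusped graph of $H_k$.
- **(D3)** Each nontrivial element of $H$ survives in $H_k$ for all large $k$. Consequently each fixed ball about $1$ in $X$ maps isometrically onto the corresponding ball in $X_k$ for all large $k$.

**Lemma 4.** *Stabilizers in $H$ of points of $\partial X$ are torsion-free.*

*Proof.* Suppose $a\ne1$ has finite order and fixes the endpoint of a geodesic ray. Then $a$ has bounded displacement along the ray.

If the ray contains infinitely many vertices $h_i\in H$, the elements $h_i^{-1}ah_i$ take finitely many values. Then $a$ has infinite centralizer, contrary to admissibility. Otherwise the ray eventually stays in one horoball, and $a$ lies in a conjugate of a free group $P$. This is also impossible. ∎

### 4.2 Proof of (b)

The group $H_k$ is hyperbolic by (D1), and it inherits property (T). Below, $C$ depends only on $\delta$.

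**There are no involutions.** An involution $a\in H_k$ moves some vertex by at most $C$. If that vertex has depth greater than $C$, then $a$ preserves its horoball. This is impossible, since $P/K_{P,k}$ has no involution.

Otherwise a conjugate of $a$ moves $1$ by at most $3C$. It is then the image of an element $\tilde a$ of a fixed finite subset of $H\setminus\{1\}$. Since $\tilde a^2\ne1$, this contradicts (D3) for large $k$.

**Torsion elements have finite centralizers.** Suppose that, for infinitely many $k$, some $a_k\ne1$ of finite order has infinite centralizer in $H_k$. Since $H_k$ is hyperbolic, this centralizer contains an element $c_k$ of infinite order.

If $c_k$ lay in a conjugate of some $P/K_{P,k}$, then so would $a_k$, by almost malnormality of peripheral subgroups. But that group would be infinite and hence torsion-free. Therefore $c_k$ is loxodromic on $X_k$.

The finite group $\langle a_k\rangle$ fixes both limit points of $c_k$, so it moves each point of a geodesic line joining them by at most $C$. The line has a vertex of depth zero, because a horoball has only one limit point. After conjugating, this vertex is $1$.

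Passing to a subsequence, we have $a_k=q_k(a)$ for a fixed $a\ne1$. By (D3), every power of $a$ moves $1\in X$ by at most $C$, so $a$ has finite order. Lift half-lines starting at $1$ to $X$ and pass to a limit. By (D3) we get a geodesic ray along which $a$ has displacement at most $C$. This contradicts Lemma 4. ∎

### 4.3 Shortest lifts

Write $|h|=d_X(1,h)$ and $|y|_k=d_{X_k}(1,y)$. Gromov products $(\,\cdot\mid\cdot\,)$ are based at $1$. For $y\in H_k$ choose a preimage $\theta_k(y)\in H$ with $|\theta_k(y)|=|y|_k$.

Let $Z=H\cup\partial X$. This is a compact metrizable $H$-space; fix a metric $d_Z$ on it. If the Gromov product of two sequences in $H$ tends to infinity, their $d_Z$-distance tends to zero.

**Lemma 5.**

*(i) If $y_k,y_k'\in H_k$ and $(y_k\mid y_k')\to\infty$, then $d_Z(\theta_k y_k,\theta_k y'_k)\to0$.*

*(ii) For each $h\in H$, $\ \sup_{y\in H_k}d_Z(\theta_k(hy),h\theta_k(y))\to0$.*

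*Proof.* A geodesic from $1$ to $\theta_k(y)$ projects to a geodesic in $X_k$.

(i) Fix $t$. For large $k$, the time-$t$ points of the two projected geodesics are within a distance $C(\delta)$. By (D3) the same is true in $X$. Hence $\liminf(\theta_ky_k\mid\theta_ky_k')\ge t-C(\delta)$, and $t$ is arbitrary.

(ii) Consider any sequence $y_k\in H_k$, passing to subsequences as needed. If $|y_k|_k$ is bounded, (D3) gives $\theta_k(hy_k)=h\theta_k(y_k)$ for large $k$.

Suppose $|y_k|_k\to\infty$. The geodesics $h[1,\theta_ky_k]$ and $[1,\theta_k(hy_k)]$ project to geodesics with the same terminal point and with initial points at distance at most $|h|$. Their time-$t$ points are therefore within $C(\delta,|h|)$. Conclude as in (i). ∎

Put $N=|F|$. By Lemma 4 and periodicity,
$$\text{for each }z\in Z,\text{ the maps }a\mapsto az\text{ and }a\mapsto a^{-1}z\text{ are injective on }F.\tag{3}$$

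**Lemma 6.** *If $g_k\in H_k$ and $|g_k|_k\to\infty$, then $\rho_{H_k}(\mathbf m_{F,g_k})\le2N^{-1/2}$ for all large $k$.*

*Proof.* Arguing along subsequences, we may assume $\theta_k(g_k^{\pm1})\to z_\pm$. Set
$$A_k^\pm=\{y\in H_k:(y\mid g_k^{\pm1})\ge|g_k|_k/2\}.$$
The identity $(g_ky\mid g_k)+(y\mid g_k^{-1})=|g_k|_k$ shows that $g_k(H_k\setminus A_k^-)\subset A_k^+$.

By Lemma 5, for each fixed $h$ the sets $\theta_k(hA_k^\pm)$ converge uniformly to $hz_\pm$. So by (3), for large $k$ the sets $aA_k^+$, $a\in F$, are pairwise disjoint, and so are the sets $a^{-1}A_k^-$. Write $\lambda=\lambda_{H_k}$. Orthogonality gives
$$\|\lambda(u_F)1_{A_k^+}\|\le N^{-1/2},\qquad\|1_{A_k^-}\lambda(u_F)\|\le N^{-1/2}.$$
Now multiply the identity
$$\lambda(g_k)=1_{A_k^+}\lambda(g_k)1_{H_k\setminus A_k^-}+\lambda(g_k)1_{A_k^-}$$
on both sides by $\lambda(u_F)$. ∎

Taking $\mathcal P=\varnothing$ and $H_k=H$ in Lemma 6 proves part (a).

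**Lemma 7.** *Fix $g\in H$, and put $\mu=u_F*\delta_g*u_F$ and $\rho=\rho_H(\mu)$. Then*
$$\limsup_k\rho_{H_k}(\mu)\le\max\{\rho^{1/3},(\rho+1/N)^{1/2}\}.$$

*Proof.* Take a Hilbert space ultraproduct $\mathcal H$ of the spaces $\ell^2(H_k)$, along a free ultrafilter realizing the limsup. The regular representations give a representation $\pi$ of $H$, and $\|\pi(\mu)\|$ equals this limsup.

Multiplication by the functions $\varphi\circ\theta_k$, for $\varphi\in C(Z)$, gives a unital representation of $C(Z)$ on $\mathcal H$. By Lemma 5(ii), its spectral measure $\mathsf E$ satisfies
$$\pi(h)\mathsf E(B)\pi(h)^{-1}=\mathsf E(hB).$$
The atomic subspace $\bigoplus_z\mathsf E(\{z\})\mathcal H$ and its orthogonal complement are therefore $\pi$-invariant. Take unit vectors $\xi,\xi'$ in one of these two subspaces, and put $c(h)=|\langle\pi(h)\xi,\xi'\rangle|$.

*Atomic case.* Put $a(z)=\|\mathsf E(\{z\})\xi\|$ and $b(z)=\|\mathsf E(\{z\})\xi'\|$. These are unit vectors in $\ell^2(Z)$, and $c(h)\le\sum_z a(z)b(hz)$. Thus
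$$c(h)^2\le\sum_z a(z)^2b(hz)^2+\sum_{z\ne z'}a(z)a(z')b(hz)b(hz').$$
By (3), $\mu\{h:hz=z'\}\le1/N$ for all $z,z'$. So the first sum has $\mu$-average at most $1/N$.

The second sum is a coefficient of the permutation representation on pairs of distinct points of $Z$. The stabilizer of such a pair is virtually cyclic, hence amenable. This representation is therefore weakly contained in $\lambda_H$, and the average is at most $\rho$. By Jensen's inequality, $\sum\mu(h)c(h)\le(\rho+1/N)^{1/2}$.

*Non-atomic case.* Let $\mathsf E_3$ be the product spectral measure on $Z^3$, acting on $\mathcal H^{\otimes 3}$. The vectors $\xi^{\otimes3}$ and $\xi'^{\otimes3}$ are supported on triples of distinct points of $\partial X$. The action of $H$ on these triples is properly discontinuous, and it is free by Lemma 4. Choose a Borel fundamental domain $D$ and put
$$a(t)=\|\mathsf E_3(tD)\xi^{\otimes3}\|,\qquad b(t)=\|\mathsf E_3(tD)\xi'^{\otimes3}\|\qquad(t\in H).$$
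These are unit vectors in $\ell^2(H)$, and $c(h)^3\le\langle\lambda_H(h)a,b\rangle$. Hence $\sum\mu(h)c(h)\le\rho^{1/3}$. ∎

**Proof of (c).** Suppose there are counterexamples $g_k$ along a subsequence. By Lemma 6, their lengths $|g_k|_k$ are bounded. Passing to a further subsequence, $g_k=q_k(g)$ for a fixed $g$, which necessarily lies outside $\operatorname{Bad}_H(F)$. Lemma 7 bounds the limsup of the radii by
$$\max\{2^{1/3}N^{-1/6},\ \sqrt3\,N^{-1/4}\}<2N^{-1/6},$$
a contradiction. ∎

## 5. Sparse uniform hypergraphs

An *$r$-graph* is a finite bipartite multigraph whose vertices are called *points* and *blocks*. Each block $e$ has exactly $r$ edges, numbered $1,\dots,r$, ending at points $e_1,\dots,e_r$. Morphisms preserve points, blocks and the numbering. A path is *reduced* if it does not backtrack.

An $r$-graph with point set $V$ and block set $E$ is *$\eta$-uniform* if
$$\Big|\mathbb E_{e\in E}\prod_i u_i(e_i)-\prod_i\mathbb E_{x\in V}u_i(x)\Big|\le\eta\qquad\text{for all }u_i:V\to[-1,1].$$

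**Lemma 8.** *Given $r\ge2$ and $0<\eta<1$, there are $c,D>0$ with the following property. For every large $v$ there is an $r$-graph $\Theta$ with $v$ points, between $v$ and $Dv$ blocks, and girth at least $c\log v$, together with locally injective morphisms $\Theta'_k\to\Theta$, $k\ge1$, such that:*

1. *$\Theta'_k$ is $\eta$-uniform;*
2. *the image of the uniform measure on the blocks of $\Theta'_k$ is within $\eta$, in $\ell^1$, of the uniform measure on the blocks of $\Theta$;*
3. *$\operatorname{girth}\Theta'_k\to\infty$, and any two distinct reduced paths in $\Theta'_k$ with the same image have length less than $\frac16\operatorname{girth}\Theta'_k$.*

*Proof.* Put
$$\beta=\eta/10,\qquad d=\lceil2r/\beta^2\rceil,\qquad\Lambda=8r^2/\beta,\qquad b=2r\Lambda d.$$
Choose an integer $D\ge d$ such that
$$2rd/D\le\beta/4,\qquad 2r^2d\sqrt{\Lambda/D}\le b^{-60}.\tag{4}$$
We use one random construction twice.

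**The random construction.** Let $\Xi$ be an $r$-graph with points $V$ and blocks $E$, and let $a\ge d$ be an integer. The $r$-graph $\Xi(a,n)$ has points $V\times[n]$ and $a|V|n$ independent random blocks. Each block chooses a uniform *type* $e\in E$ and independent uniform $t_1,\dots,t_r\in[n]$. Its $i$th point is $(e_i,t_i)$. There is a natural morphism $\Xi(a,n)\to\Xi$.

Put $p=a|V|/|E|$. We record four facts, with $\Xi$ and $a$ fixed and $n\to\infty$.

(A) If $\Xi$ is $\gamma$-uniform, then with probability tending to one $\Xi(a,n)$ is $(\gamma+\beta)$-uniform and its types are equidistributed up to $\beta$ in $\ell^1$.

Indeed, for fixed functions $u_i$ with values $\pm1$, the product over a random block has expectation $\mathbb E_{e}\prod\bar u_i(e_i)$, where $\bar u_i$ is the average over fibres. By Hoeffding's inequality, the block average deviates from this by more than $\beta$ with probability at most $2e^{-r|V|n}$. There are $2^{r|V|n}$ choices of the functions, and multilinearity extends the bound to $[-1,1]$-valued functions. Equidistribution of types is the law of large numbers.

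(B) Let $U\to\Xi$ be a map from a finite graph having $m$ vertices over blocks. The expected number of injective lifts to $\Xi(a,n)$ is at most $n^{\chi(U)}p^m$, where $\chi$ is the Euler characteristic.

Indeed, each block contributes a factor $a|V|n/|E|=pn$, each point a factor $n$, and each edge an independent condition of probability $1/n$.

(C) Suppose the points of $\Xi$ have degree at most $\Delta$, and let $b'\ge\max(2,r\Delta p)$. By (B), the expected number of cycles of length $2l$ is at most $|V|(b')^l$. Put $L=\lfloor\log n/(2\log b')\rfloor$. The expected number of cycles of length at most $2L$ is $O(\sqrt n)$. So, with probability tending to one, deleting $o(n)$ blocks makes the girth greater than $2L$.

(D) Deleting a fraction at most $2\beta$ of the blocks changes their uniform measure by at most $4\beta$ in $\ell^1$.

**Construction of $\Theta$.** Let $\Xi$ have one point and one block, and form $\Xi(D,v)$. The expected degree of the $i$th point of a given block is at most $2rD$. So a given block meets a point of degree greater than $\Lambda D$ with probability at most $2r^2/\Lambda=\beta/4$. With probability at least $3/4$, at most a fraction $\beta$ of the blocks do so.

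Delete those blocks, and delete short cycles using (C). For large $v$ we obtain a $5\beta$-uniform $r$-graph $\Theta$. It has between $Dv/2$ and $Dv$ blocks, point degrees at most $\Lambda D$, and girth at least $c\log v$, where $c=c(r,\eta)>0$.

**Construction of $\Theta'_k$.** Form $\Theta(d,n)$. Now $p\le2d/D$, so (C) applies with $b'=b$.

The probability that a given block shares its type and, for some $i$, its $i$th point with another block is at most $rp\le\beta/4$. With probability at least $3/4$, at most a fraction $\beta$ of the blocks do so. Delete these blocks, and delete short cycles using (C). The resulting morphism $\Theta'\to\Theta$ is locally injective, satisfies 1 and 2, and has girth greater than $2L$.

Put $l=\lfloor L/10\rfloor$. Suppose two distinct reduced paths of length $2l$ in $\Theta'$ start at points and have the same image. By local injectivity, they occupy different vertices at every time. Their union $U$ is a forest with at most two components and with $m\ge l$ blocks. There are $O(l^3)$ possibilities for the way the two paths overlap.

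Fix the overlap. Consider the equivalence relation on the blocks of $U$ generated by being visited at the same time. Each class has at least two elements, so there are at most $m/2$ classes. Equivalent blocks have the same type.

The common image path is determined by its initial point, its edge numbers, and the type of each class. When a class is first visited there are at most $\Lambda D$ choices for its type. So there are at most $v\,r^{2l}(\Lambda D)^{m/2}$ possible images. By (B) and (4), the expected number of these configurations in $\Theta(d,n)$ is at most
$$O(l^3)\,v\,n^2\big(2r^2d\sqrt{\Lambda/D}\big)^{l}\le O(l^3)\,v\,n^2b^{-60l}=O(l^3/n).$$
So with probability tending to one there are none. Distinct reduced paths with the same image then have length at most $2l<L/3$.

All the requirements hold together with positive probability for large $n$. Letting $n\to\infty$ gives the sequence $\Theta'_k$. ∎

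## 6. Proof of Proposition 2

Given $r$ and $\varepsilon$, put $\eta=(\varepsilon/5)^2$. Let $c$ be the constant of Lemma 8 for $(r+2,\eta)$, and define
$$\kappa(r,\varepsilon)=e^{-200/c}.$$
Write $\eta_j,c_j,\kappa_j$ for the constants attached to $\mathbf m_j$.

By property (T), high convolution powers of a lazy symmetric generating measure on $H$ have arbitrarily small norm, uniformly over representations without invariant vectors. Choose such a measure $\nu$ with this norm at most every $\eta_j$ and every $\kappa_j$. By first adding a pattern of the form $\nu'\times\nu'$, with $\nu'$ such a power, we may assume $J\ge1$. The $(r_j+2)$-pattern
$$\tilde{\mathbf m}_j=\mathbf m_j\times\nu\times\nu$$
has radius at most $\kappa_j$.

Fix a word metric $d_H$ on $H$. Below, $v\to\infty$, and implied constants may depend on $H$ and the patterns but not on $v$.

### Step 1. Random labels

Let $\Theta_j$ be given by Lemma 8 for $(r_j+2,\eta_j)$, with the same $v$ for all $j$. Give its edges length $1/\ell_j$, where $\ell_j=\lfloor c_j\log v/20\rfloor$. The disjoint union $\Theta$ is a metric graph with $O(v)$ vertices and girth at least 20. Steps 1–3 use this metric.

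Independently for each block $e$ of $\Theta_j$, choose a tuple $(g_i(e))_i$ with law $\tilde{\mathbf m}_j$. Label the edge from $e$ to $e_i$ by $g_i(e)$, and its reverse by $g_i(e)^{-1}$. Let $\operatorname{lab}\sigma\in H$ be the product of the labels along a path $\sigma$.

Put $R=\sqrt{\log v}$. The ball $B_R\subset H$ has $v^{o(1)}$ elements. With probability tending to one, the following hold.

- **(L1)** The empirical law of the tuples on $\Theta_j$ is within $\eta_j$ of $\tilde{\mathbf m}_j$ in $\ell^1$.
- **(L2)** If $\sigma,\tau$ are vertex-disjoint reduced paths of length at most 6, and $\sigma$ has length at least 1, then $\operatorname{lab}\tau\notin B_R(\operatorname{lab}\sigma)B_R$.

Condition (L1) is the law of large numbers.

For (L2), such paths are embedded and determined by their endpoints, so there are $O(v^4)$ pairs. The labels of $\sigma$ and $\tau$ are independent. If $\sigma\subset\Theta_j$, it has at least $\ell_j/2-1$ interior blocks. Each contributes an independent factor $g_i(e)^{-1}g_l(e)$ with $i\ne l$. By (1), every atom of the law of $\operatorname{lab}\sigma$ has mass at most
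$$\kappa_j^{\ell_j/2-1}=O(v^{-5}).$$
A union bound proves (L2).

Fix such a labelling. Taking $\tau$ to be a single vertex off $\sigma$ gives
$$d_H(1,\operatorname{lab}\sigma)>R\quad\text{for every reduced path }\sigma\text{ of length in }[1,6].\tag{5}$$

### Step 2. Reduced paths give quasigeodesics

Let $\sigma:\mathbb R\to\Theta$ be a reduced path of unit speed. We consider only times at which it is at a vertex. A *trace* of $\sigma$ is an $H$-valued function $x$ of these times such that
$$x(s)^{-1}x(t)=\operatorname{lab}(\sigma|_{[s,t]}).$$
We claim that, for large $v$, there are a constant $c_0>0$ independent of $v$ and a number $R_1=O(\log\log v)$ such that every trace satisfies:

- **(T1)** $d_H(x(s),x(t))\ge c_0R|s-t|$ whenever $|s-t|\ge1$. In particular $x$ is a quasigeodesic.
- **(T2)** Every geodesic line with the same endpoints as $x$ lies in the $R_1$-neighbourhood of $x$.

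Subdivide time at vertices $s_i$, with gaps in $[1,2]$. Let $z_i=x(s_i)$, and let $\gamma_i$ be a geodesic from $z_i$ to $z_{i+1}$. The corresponding part of the trace has length $O(\log v)$. By the logarithmic neighbourhood estimate [BH, III.H.1.6], $\gamma_i$ lies within $O(\log\log v)$ of that part. Hence (5) gives
$$d_H(\gamma_{i-1},\gamma_{i+1})\ge R/2 .$$

At each $z_i$, remove from $\gamma_{i-1}$ and $\gamma_i$ the adjacent subsegments of length $(z_{i-1}\mid z_{i+1})_{z_i}$. By thinness of triangles, these two subsegments are $O(1)$-close. The two pieces removed from $\gamma_i$ are thus close to $\gamma_{i-1}$ and $\gamma_{i+1}$ respectively. So a middle segment of length at least $R/2-O(1)$ remains.

Consecutive middle segments are joined by bridges of length $O(1)$. By thinness again, each consecutive pair forms a $(1,O(1))$-quasigeodesic. For large $R$, the local-to-global principle [CDP, Chapter 3] shows that the whole concatenation is a quasigeodesic, with constants depending only on $H$. Stability of quasigeodesics gives (T2).

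For (T1), use a subdivision containing $s$ and $t$. Keep only the segments between these times, and do not trim the two outer ends. The resulting quasigeodesic joins $x(s)$ to $x(t)$ and contains at least $|s-t|/2$ segments of length at least $R/2-O(1)$. This proves the claim.

Take $R_1$ larger than 1 and larger than the Hausdorff distance between any two geodesic lines with the same endpoints. Since $R_1=o(R)$, for large $v$ we also have:

- **(T3)** If $d_H(x(s),x(t))\le3R_1$, then $|s-t|<1$.

### Step 3. A trace is determined by its endpoints

**Claim.** *Let $x,y$ be traces of $\sigma,\tau$ with the same ordered pair of endpoints in $\partial H$. Then, after a translation of time, $\sigma=\tau$ and $x=y$.*

Call $(s,t)$ *matched* for $x,y$ if $x(s)$ and $y(t)$ are within $R_1$ of a common vertex of a geodesic line $\gamma$ with these endpoints. We first show that
$$(s,t)\text{ matched}\ \Longrightarrow\ d_\Theta(\sigma(s),\tau(t))<4.\tag{6}$$

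Let the common vertex be $\gamma(0)$, with $\gamma$ oriented like $x$. By (T2), choose times $s_m,t_m$, $m\in\mathbb Z$, such that $x(s_m)$ and $y(t_m)$ are within $R_1$ of $\gamma(m)$, with $(s_0,t_0)=(s,t)$. By (T3), consecutive terms of each sequence differ by less than 1. Both sequences tend to $\pm\infty$ as $m\to\pm\infty$.

Take the first $m>0$ with $\max(|s_m-s_0|,|t_m-t_0|)\ge1$. The two corresponding subpaths of $\sigma$ and $\tau$ have length less than 2, and one has length at least 1. Their labels differ by multiplication on both sides by elements of $B_{2R_1}\subset B_R$. By (L2), the subpaths meet. This proves (6).

Now fix one such line $\gamma$ and sequences $s_m,t_m$. For each $m$, join $\sigma(s_m)$ to $\tau(t_m)$ by a path of length less than 4. The resulting consecutive quadrilaterals have length less than 10, so they are null-homotopic. Therefore $\sigma$ and $\tau$ have lifts to a universal covering tree with
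$$d(\tilde\sigma(s_m),\tilde\tau(t_m))<4\quad\text{for all }m.$$
These lifts are the same oriented line. Translate time so that they agree. Then $\sigma=\tau$ and $|s_m-t_m|<4$. By (T3), both coordinates of any matched pair are within 1 of those of some $(s_m,t_m)$. Hence
$$|s-t|<6\quad\text{for every pair }(s,t)\text{ matched for }x,y.\tag{7}$$

Since $x$ and $y$ now trace the same path, $y=hx$ for some $h\in H$, and $h$ fixes both endpoints. For $n\ge0$, the trace $h^nx$ has the same endpoints, so we can choose $u_n$ with $d_H(h^nx(u_n),\gamma(0))\le R_1$.

The pair $(u_0,u_n)$ is matched for $x,h^nx$. Reduced paths of length at most 10 in $\Theta$ are geodesic, so (6) gives $|u_n-u_0|\notin[4,10]$.

The pair $(u_n,u_{n+1})$ is matched for $x,hx$, using the line $h^{-n}\gamma$. So $|u_{n+1}-u_n|<6$ by (7). By induction, $|u_n-u_0|<4$ for all $n$.

It follows that the powers of $h$ lie in a finite set. Thus $h$ has finite order and fixes a boundary point. Lemma 4, with $\mathcal P=\varnothing$, gives $h=1$. The claim is proved.

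### Step 4. The malnormal family

Consider a component of $\Theta$ that is not a tree. The labels define a homomorphism from its fundamental group to $H$, and an equivariant map $\Phi$ from the vertices of its universal cover to $H$. By (T1), $\Phi$ is a quasi-isometric embedding on the minimal invariant subtree. So the homomorphism is injective and its image $P$ is quasiconvex.

These subgroups form a malnormal family. Suppose $1\ne u\in P\cap hP'h^{-1}$. Let $\tilde\sigma$ and $\tilde\tau$ be the oriented axes of $u$ and $h^{-1}uh$ in the corresponding trees. The traces $\Phi\tilde\sigma$ and $h\Phi'\tilde\tau$ have the same endpoints. By Step 3 the components coincide and, after translating time, $\tilde\tau=p\tilde\sigma$ for some $p\in P$ and
$$\Phi\tilde\sigma=h\Phi\tilde\tau=hp\,\Phi\tilde\sigma.$$
Hence $h=p^{-1}\in P$.

If $w$ has infinite order, add $E(w)=\langle w_0\rangle$ to the family. It remains malnormal for large $v$. Indeed, by (T1) every nontrivial element of every $P$ has stable word length at least $20c_0R$. So $P$ contains no conjugate of $w_0$. Being malnormal, it then contains no conjugate of a nontrivial power of $w_0$.

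Fix such a $v$, and call the resulting family $\mathcal P$.

### Step 5. The fillings

We use the following theorem of Gromov and Ollivier [Oll, Theorem 1].

> Let a finite graph of girth $\gamma$ be labelled by a finite alphabet $S$ so that reduced paths have reduced labels. Suppose any two distinct reduced paths with the same label have length less than $\gamma/6$. Then $\langle S\mid\text{labels of closed paths}\rangle$ is torsion-free and hyperbolic, and no nonempty reduced word of length less than $\gamma/2$ is trivial in it.

Apply it to the graph $\Theta'_{j,k}$ of Lemma 8, taking the edges of $\Theta_j$ as the alphabet.

Attach discs to $\Theta_j$ along the images of all cycles of $\Theta'_{j,k}$. A component with fundamental group $P$ acquires a fundamental group $P/K_{P,k}$; this defines $K_{P,k}$. Identifying all the vertices shows that the group in the quoted theorem is the free product of these quotients and a free group.

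Each $P/K_{P,k}$ is therefore torsion-free hyperbolic. Since the girths tend to infinity, each nontrivial element of $P$ lies in only finitely many $K_{P,k}$. For the member $E(w)$, if present, take the kernel $\langle w_0^{2k+1}\rangle$.

This is a filling sequence, and $w$ has finite order in every $H_k$. The graph $\Theta_1$ has at least as many blocks as points, so it contains a cycle. By (D1), for large $k$ the group $H_k$ contains a nontrivial torsion-free group $P/K_{P,k}$, and so is infinite.

### Step 6. The correlation estimate

Fix $j$ and drop it from the notation. Pull the $H$-labels back to $\Theta'_k$. Every closed path there has trivial label in $H_k$. So there is a map $\psi$ from the vertices of $\Theta'_k$ to $H_k$ with
$$\psi(e_i)=\psi(e)g_i(e).$$

Consider an ergodic action of $H_k$. Define $Af=\mathbb E_x\,\psi(x)f$, the average being over the points $x$ of $\Theta'_k$. For $f_1,\dots,f_{r+2}:\Omega\to[-1,1]$ and each block $e$, invariance of the measure gives
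$$\int\prod_i g_i(e)f_i=\int\prod_i\psi(e_i)f_i .$$

Average over $e$. By (L1) and Lemma 8(2), the left side is within $2\eta$ of $I(\tilde{\mathbf m};f_1,\dots,f_{r+2})$. On the right, apply $\eta$-uniformity for each $\omega\in\Omega$ to the functions $u_i(x)=(\psi(x)f_i)(\omega)$. We obtain
$$\Big|I(\tilde{\mathbf m};f_1,\dots,f_{r+2})-\int\prod_iAf_i\Big|\le3\eta.\tag{8}$$

Let $f:\Omega\to[-1,1]$ have mean zero, and let $\pi$ be the Koopman representation on $L^2_0$. Apply (8) to $(1,\dots,1,f,f)$. The last two coordinates of $\tilde{\mathbf m}$ are independent with law $\nu$, so
$$\|Af\|_2^2\le\|\pi(\nu)f\|_2^2+3\eta\le4\eta.$$
Finally apply (8) to $(f_1,\dots,f_r,1,1)$, where some $f_i$ has mean zero. This gives
$$|I(\mathbf m;f_1,\dots,f_r)|\le3\eta+2\sqrt\eta\le5\sqrt\eta=\varepsilon.$$
Thus $\mathbf m$ is $\varepsilon$-mixing in $H_k$. This proves Proposition 2 and completes the proof of Theorem 1. ∎

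## 7. A remark on density

The group $G$ is nonamenable, so it has no Følner density. Ryzhikov's literal statement about density and rigidity already fails for the integer Heisenberg group, for an elementary reason.

Let that group be generated by $x$ and $y$, with $z=[x,y]$ central. The subgroup $M=\langle y,z\rangle$ is normal of infinite index, so it has density zero along every Følner sequence. Suppose an action on a nontrivial probability space is mixing along $M$ and is rigid along a sequence $g_k\to\infty$.

The commutators $[g_k,y]=z^{n_k}$ then also converge to the identity transformation. Mixing along $M$ forces $n_k$ to be bounded. It also prevents any nonzero power of $z$ from acting trivially. So $n_k=0$ eventually, which means $g_k\in M$. This contradicts mixing along $M$.
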